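\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,a4wide}

\def\C{\mathbb C}
\def\Q{\mathbf Q}
\def\Z{\mathbf Z}
\def\E{\mathcal E}
\def\A{\mathcal A}
\def\OO{\mathcal O}
\def\V{\mathcal V}
\def\W{\mathcal W}
\def\X{\mathcal X}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\End}{End}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newenvironment{Proof}{\noindent\emph{Proof.}}{\hfill$\square$\medskip}

\title{Irrationality of $p$-adic Eisenstein periods\\ of elliptic curves for all $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}

More than twenty years ago Calegari~\cite{Cal} proved that $\zeta_2(3)$ and
$\zeta_3(3)$ are irrational, by viewing $\zeta_p(1+2k)/2$ as the value at the
cusp $\infty$ of the overconvergent Eisenstein series
$$E_{-2k} = \frac{\zeta_p(1+2k)}{2} + \sum_{n=1}^{\infty} q^n
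\sum_{d \mid n,\ p \nmid d} d^{-2k-1}.$$
Much has been learnt about these constant terms since. The number
$\zeta_2(5)$ is irrational~\cite{CDT},~\cite{LSZ}. For every $p$,
Sprang~\cite{Sp} proved an analogue of the Ball--Rivoal theorem~\cite{BR}: the
first $s$ of them span a space of dimension $\gg \log s$. Lai and
Sprang~\cite{LS} showed that $\gg (s/\log s)^{1/2}$ of them are irrational.

All of this concerns one point of $X_0(p)$. The form $E_{-2k}$ is defined on a
large region $\X$, made up of the ordinary component containing $\infty$ and
the supersingular annuli, and its values at the other algebraic points of $\X$
are also $p$-adic periods. On the ordinary locus such values describe the
syntomic regulators of Eisenstein classes~\cite{BK}. At an ordinary curve with
complex multiplication they give values of Katz's $p$-adic $L$-function
outside its range of interpolation~\cite{K2},~\cite{K3}. We know of no earlier
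irrationality result for these numbers. We shall prove one for every prime
and every elliptic curve.

\begin{theorem} \label{main}
Let $p$ be a prime and $F \subset \C_p$ a number field. Let $\E/F$ be an
elliptic curve, $\omega \ne 0$ an invariant differential defined over $F$, and
$C$ a subgroup of order $p$ such that $(\E,C) \in \X$. Put $\theta = 2/3$ if
$\E$ has complex multiplication and $\theta = 3/5$ otherwise. Then there is a
constant $c > 0$ such that, for all $s \ge 2$,
$$\dim_F \Big( F + \sum_{k=1}^{s} F \cdot E_{-2k}(\E,C,\omega) \Big)
\ \ge\ c \left( \frac{s}{\log s} \right)^{\theta}.$$
In particular, infinitely many of the values $E_{-2k}(\E,C,\omega)$ lie
outside any given number field.
\end{theorem}

Every curve has at least one such subgroup $C$. Both exponents are larger than
the exponent $1/2$ in the bounds of~\cite{LS} for $p$-adic zeta values and
of~\cite{F2},~\cite{FLSZ} for real ones. The theorem does not identify any
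single irrational value, and it has no bearing on the conjecture
in~\cite{Cal} that $\zeta_p(1+2k)$ never vanishes.

Our starting point is that $E_{-2k}(\E,C,\omega)$ is a $p$-adic integral of
$z^{2k+1} \wp(z)\, dz$ between torsion points. We form a matrix whose entries
are integrals of products $fg$, where $f$ and $g$ are polynomials in $z$ with
elliptic coefficients. The integration takes place within one $p$-adic disc,
so the minors are very small, for the same reason as in Laurent's
interpolation determinants~\cite{Lau}. Composing $f$ with endomorphisms of
$\E$ gives many more columns and no new periods, and this is what takes the
exponent past $1/2$.

We borrow several ideas from work on zeta values. From Fischler~\cite{F2} we
take the bound for denominators which is only polynomial in the weight, the
use of many solutions of one differential system in Shidlovsky's lemma, and
the remark that non-degeneracy is only needed for the coefficient of $1$. The
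endomorphisms are the counterpart of the distribution relations
in~\cite{FSZ}, although we use them to enlarge a matrix and not to eliminate
unwanted values. Determinants of linear forms are also central to Fauzan's
work on $\zeta(5)$~\cite{Fau} and to~\cite{FLSZ}.

\section{Preliminary Remarks and Definitions}

\subsection{Linear Independence in $\C_p$}

For a place $v$ of $F$, let $\|\cdot\|_v$ extend the usual absolute value on
$\Q_v$, and put $n_v = [F_v:\Q_v]/[F:\Q]$. We write $v_0$ for the place given
by $F \subset \C_p$, and $\|\cdot\|_p$ for the absolute value on $\C_p$. The
\emph{height} of a vector $a = (a_i)$ over $F$ is
$\sum_v n_v \log \|a\|_v^{+}$, where $\|a\|^{+}_v = \max(1, \max_i \|a_i\|_v)$.

\begin{lemma}[Liouville inequality for minors] \label{criterion}
Let $\xi_0 = 1, \xi_1, \ldots, \xi_{\delta-1} \in \C_p$. Let
$M_0, \ldots, M_{\delta-1}$ be matrices over $F$ of the same size, with $N$
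rows, and put $M = \sum \xi_\nu M_\nu$. Suppose that
\begin{enumerate}
\item[(a)] the rows of $M_0$ are linearly independent modulo the span of the
rows of $M_1, \ldots, M_{\delta-1}$;
\item[(b)] each column of the matrix obtained by stacking all the $M_\nu$ has
height at most $H$.
\end{enumerate}
Then $M$ has an $N \times N$ minor of absolute value at least
$\exp\big(-[F:\Q]\, \delta N (H + \log \delta N)\big)$.
\end{lemma}

\begin{Proof}
Take all the rows of $M_0$ together with a maximal independent set of rows of
the other $M_\nu$. By (a) they are independent, so we can choose columns giving
a determinant $\Delta \in F^{\times}$ of size at most $\delta N$. Let $\Pi_v$ be
the product of $\|a\|^{+}_v$ over its columns $a$. Then
$\|\Delta\|_v \le \Pi_v$ at finite places and
$\|\Delta\|_v \le (\delta N)!\, \Pi_v$ at infinite ones.

Replacing the rows of $M_0$ by those of $M$ does not change $\Delta$. Laplace
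expansion along these rows gives $\|\Delta\|_{v_0} \le \epsilon\, \Pi_{v_0}$,
where $\epsilon$ is the largest absolute value of an $N \times N$ minor of $M$.
By the product formula
$n_{v_0} \log \epsilon + \delta N (H + \log \delta N) \ge 0$. Since
$n_{v_0} \ge 1/[F:\Q]$, the lemma follows.
\end{Proof}

\subsection{Overconvergent Eisenstein Series and Elliptic Integrals}

The series $E_{-2k}$, for $k \ge 1$, is an overconvergent eigenform of weight
$-2k$~\cite{Col}, and it extends to the connected rigid space
$\X$~\cite{Buz}; see also~\cite{Cal}. We regard it as a function of triples
$(\E,C,\omega)$ which is multiplied by $\lambda^{2k}$ when $\omega$ is
multiplied by $\lambda$. We shall use the fact that a non-zero constant is not
the $q$-expansion of a $p$-adic modular form of non-zero weight
(\cite{K1}, \S4.4).

An elliptic curve over $\C_p$ has a Weierstrass equation
\begin{equation} \label{weier}
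y^2 + a_1 xy + a_3 y = x^3 + a_2 x^2 + a_4 x + a_6
\end{equation}
with integral coefficients and smooth or nodal reduction. The parameter
$u = -x/y$ at the origin $O$ identifies the kernel of reduction with the open
unit disc, and $(\E,C)$ lies in $\X$ exactly when $C$ is contained in this
disc. Take $\omega = dx/(2y + a_1 x + a_3)$. Then $u^2 x$, $u^3 y$ and
$\omega/du$ are power series in $u$ over $\Z[a_1,\ldots,a_6]$. Put
$$z = \int_O \omega = u + \cdots, \qquad D = \frac{d}{dz}, \qquad
\wp = x + \frac{a_1^2 + 4a_2}{12}.$$
The logarithm $z$ converges on the disc and vanishes on $C$.

Let $h$ be a Laurent series in $u$, with finitely many negative powers,
convergent on the punctured disc. Writing $h\omega = \sum h_i u^i\, du$, we
define
$$I(h) = \sum_{P \in C \setminus O}\ \sum_{i \ne -1} \frac{h_i\, u(P)^{i+1}}{i+1}.$$
If $\Res$ denotes the residue at $O$, then
\begin{equation} \label{exact}
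I(Dh) = \sum_{P \in C \setminus O} h(P) - (p-1) \Res\Big( h\, \frac{du}{u} \Big).
\end{equation}
In particular $I(z^j) = 0$ for $j \ge 0$. We put
$\eta_j = I(z^j x) = I(z^j \wp)$.

\begin{lemma} \label{periods}
For $k \ge 1$ we have $\eta_{2k} = 0$ and
$$\eta_{2k+1} = 2p\,(2k+1)!\, E_{-2k}(\E,C,\omega).$$
If the equation~$(\ref{weier})$ is defined over $F$, then $\eta_0 \in F$.
\end{lemma}

\begin{Proof}
For even $j$ the form $z^j \wp\, \omega$ has an odd primitive, defined over the
same field as~(\ref{weier}). The values of this primitive on $C \setminus O$
sum to zero, and it vanishes at $O$ if $j \ge 2$. By~(\ref{exact}) this gives
the claims for even $j$.

Let $j = 2k+1$. Then $\eta_j = \sum_{P \in C} \int_O^P z^j \wp\, \omega$ depends
only on $(\E,C,\omega)$ and has weight $-2k$. It is rigid analytic on the
non-cuspidal part of $\X$. Indeed, after adding a level structure prime to
$p$, this space is admissibly covered by affinoids on which the universal curve
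has an equation~(\ref{weier}). On such an affinoid the coefficient of $u^i$ in
the primitive has norm $O(i^{j+1})$. The $u(P)$ are functions on a finite
\'etale cover, of norm less than $1$ by the maximum principle. So the series
for $\eta_j$ converges uniformly.

On the Tate curve, with multiplicative coordinate $T$, we have $C = \mu_p$,
$z = \log T$ and
$$x = \frac{T}{(1-T)^2} + \sum_{n \ge 1} q^n \sum_{d \mid n} d\,(T^d + T^{-d} - 2).$$
For a non-zero integer $d$, integration by parts gives
$$\sum_{\zeta \in \mu_p} \int_1^{\zeta} z^j T^d\, dz
= - \frac{j!}{d^{j+1}} \sum_{\zeta \in \mu_p} (\zeta^d - 1),$$
which is $p \cdot j!/d^{j+1}$ if $p \nmid d$ and zero otherwise. Hence $\eta_j$
is holomorphic at $\infty$, and $\eta_j - 2p \cdot j!\, E_{-2k}$ is a form of
weight $-2k$ with constant $q$-expansion. The constant must be zero, and so
the form vanishes on the connected space $\X$.
\end{Proof}

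\subsection{Orders of Vanishing}

We need Shidlovsky's lemma for several solutions at once
(compare~\cite{BB},~\cite{F1}). The proof on an elliptic curve is short.

\begin{lemma} \label{shid}
Let $\V$ be a vector bundle of rank $t$ on a complex elliptic curve, with a
meromorphic connection having at most simple poles. There is a constant
$c_{\V}$, depending only on $\V$ and the connection, with the following
property. Let $\sigma$ be a section of $\V$ which is holomorphic except for a
pole of order at most $e$ at $O$. Let $\ell_1, \ldots, \ell_\mu$ be horizontal
holomorphic germs at $O$ of the dual bundle, such that the functions
$\ell_i(\sigma)$ are linearly independent over $\C$. Then
$$\sum_{i=1}^{\mu} \ord_O \ell_i(\sigma) \le te + c_{\V}.$$
\end{lemma}

\begin{Proof}
Write $D$ for the connection along $d/dz$, and $O(1)$ for quantities bounded
in terms of $(\V,D)$. Let $\W \subset \V$ be the saturated subbundle spanned
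generically by the $D^i \sigma$, and let $k \le t$ be its rank. It inherits a
connection with at most simple poles, and
$$\tau = \sigma \wedge D\sigma \wedge \cdots \wedge D^{k-1}\sigma$$
is a non-zero meromorphic section of $\det \W$. The poles of $\tau$ away from
$O$ have bounded total order. The degree of $\det \W$ is bounded above, since
it is a line subbundle of $\bigwedge^k \V$. Hence $\ord_O \tau \le O(1)$.

The restrictions of the $\ell_i$ to $\W$ are horizontal and independent over
$\C$. Their wedge product $\ell$ is therefore a non-zero horizontal germ of
$\bigwedge^\mu \W^{*}$. Up to sign, its order at $O$ is an eigenvalue of the
residue of the connection on $\bigwedge^\mu \W^{*}$, and so a sum of
eigenvalues of the residue on $\V$. Thus $\ord_O \ell = O(1)$. The contraction
of $\tau$ with $\ell$ has order $\ord_O \tau + \ord_O \ell \le O(1)$.

This contraction is also a sum of terms, each of which is a $\mu \times \mu$
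minor of the matrix $(D^j (\ell_i(\sigma)))_{i,j}$ times a wedge of $k - \mu$
of the $D^j \sigma$, with $j < k$ throughout. So its order is at least
$\sum_i \ord_O \ell_i(\sigma) - te - O(1)$.
\end{Proof}

\section{The irrationality of $E_{-2k}(\E,C,\omega)$ for many $k$}

\subsection{The Linear Forms}

Enlarging $F$ cannot increase the dimension in Theorem~\ref{main}, and scaling
$\omega$ by an element of $F^{\times}$ does not change it. So we may assume that
the points of $C$ and all endomorphisms of $\E$ are defined over $F$, that $\E$
has an equation~(\ref{weier}) over $\OO_F$ with smooth or nodal reduction at
$v_0$, and that $\omega = dx/(2y + a_1x + a_3)$. Put $R = F[x,y]$, the ring of
functions on $\E$ with no pole outside $O$.

Fix an integer $s \ge 2$. Let $V \subset \C_p$ be the $F$-span of
$1, \eta_1, \ldots, \eta_{2s}$, and choose a basis
$\xi_0 = 1, \xi_1, \ldots, \xi_{\delta - 1}$ of $V$. By Lemma~\ref{periods},
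$\delta$ exceeds the dimension in Theorem~\ref{main} by at most one. We shall
bound $\delta$ from below by letting an auxiliary integer $n$ tend to infinity.
The positive constants $c_1, c_2, \ldots$ depend on neither $s$ nor $n$. Terms
$O_s(1)$ may depend on $s$ and on the basis of $V$, but not on $n$.

We first express $I$ as a residue. Define $r_0$ by $r_0 \omega = (p-1)\,du/u$.
Choose $r \in F(\E)$ such that $r\omega$ has simple poles on $C$ and no others,
with residue $p-1$ at $O$ and $-1$ at the remaining points. By the residue
theorem,
\begin{equation} \label{eval}
\Res(h r \omega) = \sum_{P \in C \setminus O} h(P) \qquad (h \in R).
\end{equation}
The function $r_0 - r$ is regular at $O$. Since $\eta_0 \in F$, we may add a
constant to $r$ so that $(r_0 - r)(O) = \eta_0$. Define power series $\Phi_j$ in
$u$, for $0 \le j < 2s$, by
\begin{equation} \label{phi}
\begin{aligned}
D\Phi_0 &= r_0 - r, & \Phi_0(O) &= \eta_1 - (p-1), \\
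D\Phi_j &= j \Phi_{j-1} + z^j r_0, \qquad & \Phi_j(O) &= \eta_{j+1}/(j+1) \qquad (j \ge 1).
\end{aligned}
\end{equation}
Their coefficients lie in $V$, so $\Phi_j = \sum_\nu \xi_\nu \Phi_j^\nu$ with
$\Phi_j^\nu \in F[[u]]$. The $\Phi^0_j$ satisfy the differential
equations~(\ref{phi}). For $\nu \ne 0$ the $\Phi_j^\nu$ satisfy the same
equations without the terms in $r$ and $r_0$, and so are polynomials in $z$.

\begin{lemma} \label{residue}
If $h \in R$ and $0 \le j < 2s$, then $I(h z^j) = \Res(h \Phi_j \omega)$.
\end{lemma}

\begin{Proof}
We use induction on $j$, and the decomposition $R = F + Fx + DR$. For $h = 1$
both sides vanish. For $h = x$ the right side is $(D\Phi_j)(O)$, which is
$\eta_j$ by our choice of constants. For $g \in R$, equations~(\ref{exact})
and~(\ref{eval}) give
$$I(z^j Dg) + j I(z^{j-1} g) = - \Res\big( g\,(D\Phi_j - j\Phi_{j-1})\, \omega \big)
= \Res(Dg \cdot \Phi_j \omega) + j \Res(g \Phi_{j-1} \omega),$$
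where terms with a factor $j$ are absent if $j = 0$. This settles $h = Dg$.
\end{Proof}

Next we choose the endomorphisms. Let $K = \End(\E) \otimes \Q$, embedded in $F$
by $\alpha^{*}\omega = \alpha \omega$, and put $\kappa = [K:\Q]/2$. Choose a
positive integer $e_0$ with $e_0 \OO_K \subset \End(\E)$, and put
$e_1 = 3pe_0$. For $B \ge 1$ let
$$\A(B) = \{ \alpha \in 1 + e_1 \OO_K : \deg \alpha \le B \}.$$
Since $\deg \alpha = |\alpha|^2$, this set has at least $c_1 B^{\kappa}$
elements. Let $B$ be the least positive integer such that
$B \cdot \#\A(B) \ge \delta$, and write $\A = \A(B)$. Then
\begin{equation} \label{choice}
\delta \le B \cdot \#\A, \qquad B \le c_2\, \delta^{1/(1+\kappa)}.
\end{equation}
For $\alpha \in \A$ we have $z \circ \alpha = \alpha z$. Comparing divisors and
leading terms shows that $x \circ \alpha = \varphi_\alpha/\psi_\alpha$, where
\begin{equation} \label{division}
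\psi_\alpha = \prod_{\alpha Q = O,\ Q \ne O} (x - x(Q)), \qquad
\varphi_\alpha = \alpha^{-2} \prod_{\alpha Q = Q_0} (x - x(Q))
\end{equation}
lie in $F[x]$, and $Q_0$ is a fixed point with $x(Q_0) = 0$.

Now let $n \ge 1$, and put
$$N = ns, \qquad m = 9Bn, \qquad L = m + 2Bn = 11Bn.$$
We define matrices $M_\nu$ over $F$. Their $N$ rows are indexed by pairs $(i,j)$
with $0 \le i < n$ and $0 \le j < s$. Their columns are indexed by triples
$(\alpha, b, G)$, where $\alpha \in \A$, $0 \le b < s$, and $G$ is a monomial
$x^a$ or $x^a y$ with a pole of order at most $m$ at $O$. The entries are
\begin{equation} \label{entry}
\alpha^j \Res\big( \varphi_\alpha^{\,i}\, \psi_\alpha^{\,n-i}\, G\, \Phi^\nu_{j+b}\, \omega \big).
\end{equation}
By Lemma~\ref{residue}, the matrix $M = \sum \xi_\nu M_\nu$ has entries
\begin{equation} \label{combined}
I\big( ((x^i z^j) \circ \alpha) \cdot \psi_\alpha^{\,n}\, G\, z^b \big).
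\end{equation}

\subsection{The Estimates}

In the first estimate it is essential that $s$ enters only through $\log s$.

\begin{lemma} \label{height}
Each column of the matrix obtained by stacking the $M_\nu$ has height at most
$c_3 L \log s + O_s(1)$.
\end{lemma}

\begin{Proof}
We begin with the denominators of $\Phi_j^\nu$. By~(\ref{phi}) this series is
an $F$-linear combination of iterated integrals from $O$, of length at most
$2s$, in the forms $\omega$, $(r_0 - r)\omega$ and $du/u$. The last form occurs
at most once in each integral. As $r$ is a quotient of two elements of
$\OO_F((u))$, there is a positive integer $e_2$, independent of $s$, such that
the substitution $u = e_2 u'$ puts the first two forms in $\OO_F[[u']]\,du'$.

Integration against either of those two forms raises the exponent of $u'$ and
divides by the new exponent. So for $l \le L$ the coefficient of $u'^{\,l}$ in
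one of our integrals is an $\OO_F$-linear combination of numbers
$$\frac{1}{l_0\, l_1 \cdots l_a}, \qquad 1 \le l_0 \le L, \quad
1 \le l_1 < \cdots < l_a \le L, \quad a \le 2s.$$
A prime power $P$ divides at most $\min(2s, \lfloor L/P \rfloor)$ of
$l_1, \ldots, l_a$. Hence, if $d_l \le 4^l$ is the least common multiple of the
positive integers up to $l$, every such denominator divides
$d_L \prod_{a=1}^{2s} d_{\lfloor L/a \rfloor}$. It follows that the coefficients
of $u^0, \ldots, u^L$ in all the $\Phi^\nu_j$ have a common denominator
$d \in \Z$ with $\log d \le c_4 L \log s + O_s(1)$.

Let $T_{\alpha,v} = \|a\|_v^{+}$, where $a$ is the vector of all coefficients of
$\varphi_\alpha$ and $\psi_\alpha$. The points $Q$ in~(\ref{division}) have
canonical height at most that of $Q_0$, so the $x(Q)$ have bounded Weil height.
Each polynomial has at most $B$ roots, and $\alpha$ has height at most $\log B$.
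Therefore $\sum_v n_v \log T_{\alpha,v} \le c_5 B$.

The function $\varphi_\alpha^{\,i} \psi_\alpha^{\,n-i} G$ has a pole of order at
most $L$. At a finite place the entry~(\ref{entry}) is therefore at most
$T_{\alpha,v}^n \|d\|_v^{-1}$ in absolute value. At an infinite place, choose a
small closed disc about $u = 0$ on which $u^2x$, $u^3y$, $\omega$ and $r_0 - r$
are holomorphic. This disc does not depend on $s$, and all the $\Phi_j^\nu$ are
holomorphic on it. Cauchy's formula bounds~(\ref{entry}) by
$T_{\alpha,v}^n \exp(c_6 L + O_s(1))$. Summing over $v$ proves the lemma.
\end{Proof}

We now turn to the $p$-adic size of the minors.

\begin{lemma} \label{small}
Every $N \times N$ minor of $M$ has absolute value at most
$$\exp\big( -c_7 N^2 + c_8 N L + N \cdot O_s(1) \big).$$
\end{lemma}

\begin{Proof}
Fix $\rho < 1$ larger than all the $\|u(P)\|_p$ with $P \in C$, and write
$|\sum a_l u^l|_\rho = \max_l \|a_l\|_p\, \rho^l$. If $h$ has a pole of order at
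most $L$, then the definition of $I$ and the bound $\|1/l\|_p \le |l|$ give
\begin{equation} \label{cont}
\|I(h)\|_p \le c_9^L\, |u^L h|_\rho.
\end{equation}

Expand $x^i z^j = \sum_{l \ge 0} a_l(i,j)\, u^{l - 2n}$. The series $u^{2n}x^i$
is integral and $z$ converges on the open unit disc. Estimating at radius
$\rho^{1/2}$, we get $\|a_l(i,j)\|_p \le \rho^{-l/2} \exp(O_s(1))$.

Each $\alpha \in \A$ acts on the formal group by an integral power series
$[\alpha](u) = \alpha u + \cdots$. (If $\alpha \notin \Z$, then $\E$ has good
reduction at $v_0$, and $\alpha$ extends to the smooth model.) As
$\alpha \equiv 1 \bmod p$, the series $[\alpha](u)/u$ is a unit. Also
$\deg \alpha$ is prime to $p$, so $\psi_\alpha$ is integral at $v_0$. Thus
$u^{L - 2n} \psi_\alpha^{\,n} G$ is an integral power series. By~(\ref{cont}),
the numbers
$$b_l(\alpha,b,G) = I\big( [\alpha](u)^{l - 2n}\, \psi_\alpha^{\,n}\, G\, z^b \big)$$
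have absolute value at most $\rho^l c_9^L \exp(O_s(1))$, and the
entry~(\ref{combined}) is $\sum_{l} a_l(i,j)\, b_l(\alpha,b,G)$.

Now apply the Cauchy--Binet formula. Each term involves $N$ distinct values of
$l$, whose sum is at least $N(N-1)/2$. So every minor has absolute value at
most $\rho^{N(N-1)/4}\, c_9^{NL} \exp(N \cdot O_s(1))$.
\end{Proof}

\subsection{Non-vanishing}

It remains to check condition (a) of Lemma~\ref{criterion}. We know nothing
about the matrices $M_\nu$ with $\nu \ne 0$, except that they come from
polynomials in $z$. This is enough, because $M_0$ comes from functions with
logarithmic branch points.

\begin{lemma} \label{nonzero}
If $n$ is sufficiently large, then the rows of $M_0$ are linearly independent
modulo the span of the rows of $M_1, \ldots, M_{\delta-1}$.
\end{lemma}

\begin{Proof}
Suppose not. Then there are $f_{\nu,j} \in F[x]$ of degree less than $n$, for
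$0 \le \nu < \delta$ and $0 \le j < s$, with some $f_{0,j} \ne 0$, such that the
series
$$\Psi_{\alpha,b} = \psi_\alpha^{\,n} \sum_{\nu,j} \alpha^j\, (f_{\nu,j} \circ \alpha)\, \Phi^\nu_{j+b}$$
satisfy $\Res(G \Psi_{\alpha,b}\, \omega) = 0$ for every column $(\alpha,b,G)$.
Embed $F$ in $\C$ and write $\E(\C) = \C/\Lambda$, with coordinate $z$. We regard
all our series as germs of functions of $z$. Let $\Lambda' \supset \Lambda$ be
the preimage of $C$ in $\C$.

\medskip

\noindent\emph{Step 1: functions with a zero of order $m$.}
Taking $G = 1$ shows that $\Psi_{\alpha,b}\,\omega$ has no residue. So there is
a $\chi \in R \otimes_F \C$ with $\Psi_{\alpha,b} - \chi = O(z)$. By the residue
theorem $\Res(G \chi \omega) = 0$. Since the monomials $G$ have poles of every
order from $2$ to $m$, it follows that $\Psi_{\alpha,b} - \chi = O(z^m)$.
Dividing by $\psi_\alpha^{\,n}$, we obtain
\begin{equation} \label{pade}
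\sum_{\nu,j} \alpha^j f_{\nu,j}(\alpha z)\, \Phi^\nu_{j+b}(z) - g_{\alpha,b}(z) = O(z^m),
\end{equation}
where $g_{\alpha,b} = \chi/\psi_\alpha^{\,n}$. This elliptic function has poles
only on $\ker \alpha$, and they have order at most $2n$. At $O$ this follows
from~(\ref{pade}), and at the other points it holds because $\psi_\alpha$ has
double zeros.

For $1 \le b < s$ and $0 \le j < s$ put
$$Y^\nu_{j,b}(z) = \sum_{i=0}^{b} \binom{b}{i} (-z)^{b-i}\, \Phi^\nu_{j+i}(z).$$
These are polynomials if $\nu \ne 0$. When we differentiate using~(\ref{phi}),
the terms in $r_0$ add up to $z^j (z - z)^b r_0 = 0$, and we find
\begin{equation} \label{Y}
DY^\nu_{j,b} = j\, Y^\nu_{j-1,b} \ \ (j \ge 1), \qquad
DY^0_{0,b} = -(-z)^b r, \qquad DY^\nu_{0,b} = 0 \ \ (\nu \ne 0).
\end{equation}
Take the same combination of the relations~(\ref{pade}) and replace $z$ by
$z/\alpha$. For $\alpha \in \A$ and $1 \le b < s$, this shows that
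$$S_{\alpha,b}(z) = \sum_{\nu,j} f_{\nu,j}(z)\, \alpha^j\, Y^\nu_{j,b}(z/\alpha)
- \sum_{i=0}^{b} \binom{b}{i} (-z/\alpha)^{b-i}\, g_{\alpha,i}(z/\alpha)$$
vanishes to order at least $m$ at $z = 0$.

\medskip

\noindent\emph{Step 2: the $S_{\alpha,b}$ are linearly independent over $\C$.}
Suppose that $\sum \gamma_{\beta,b} S_{\beta,b} = 0$ is a non-trivial relation,
and let $\alpha$ have least degree among the $\beta$ which occur in it.

Let $\Lambda'' = \OO_K \Lambda'$. This is a lattice, and
$e_1 \Lambda'' \subset \Lambda$. The primes $\mathfrak q$ of $\OO_K$ which
divide some element of $\A$ do not divide $e_1$. By the Chinese remainder
theorem, infinitely many non-zero $\lambda \in e_1\Lambda''$ lie outside
$\mathfrak q \Lambda''$ for all these $\mathfrak q$. Choose one of them with
$\sum_b \gamma_{\alpha,b} (-\lambda)^b \ne 0$.

We claim that $\alpha\lambda \notin \beta\Lambda'$ for every other $\beta$
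occurring in the relation. As $e_1 > 2$, no root of unity in $K$ other than $1$
is congruent to $1$ modulo $e_1$. So $\alpha$ and $\beta$ are not associates.
Since $\deg \beta \ge \deg \alpha$, some $\mathfrak q$ divides $\beta$ to a
higher power than $\alpha$. Then $\alpha\lambda \in \beta\Lambda''$ would force
$\lambda \in \mathfrak q \Lambda''$, which proves the claim.

By~(\ref{Y}), the function $Y^0_{j,b}(z)$ differs by a polynomial from
$$- \int_0^z (z - w)^j (-w)^b\, r(w)\, dw.$$
The poles of $r$ are the points of $\Lambda'$, and its residue at
$\lambda \in \Lambda$ is $p-1$. Continue the relation along a loop which winds
once around $\alpha\lambda$ and around no other point of $\Lambda''$. By the
claim, the $S_{\beta,b}$ with $\beta \ne \alpha$ which occur in it are unchanged.
The total change is therefore
$$-2\pi i\,(p-1) \Big( \sum_b \gamma_{\alpha,b} (-\lambda)^b \Big)
\sum_j f_{0,j}(z)\,(z - \alpha\lambda)^j.$$
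This is not zero, since some $f_{0,j} \ne 0$ and $z$ is transcendental over the
field of elliptic functions. So there is no such relation.

\medskip

\noindent\emph{Step 3: counting zeros.}
Consider the vector bundle
$$\V = \bigoplus_{\nu,j} \OO_{\E}\, \mathbf y_{\nu,j} \ \oplus\
\bigoplus_{\alpha \in \A}\ \bigoplus_{i=0}^{s-1} (\alpha_* \OO_{\E})\, \mathbf e_{\alpha,i}.$$
We write sections of $\alpha_*\OO_\E$ as functions $g(z/\alpha)$. Since $\alpha$
is \'etale, $D = d/dz$ acts on them. Give $\V$ the connection
$$D\mathbf y_{\nu,j} = j\, \mathbf y_{\nu,j-1} \ \ (j \ge 1), \qquad
D\mathbf y_{\nu,0} = 0 \ \ (\nu \ne 0),$$
$$D\mathbf y_{0,0} = -\sum_{\alpha \in \A} \frac{r(z/\alpha)}{\alpha}\, \mathbf e_{\alpha,0},
\qquad D\mathbf e_{\alpha,i} = -\frac{i+1}{\alpha}\, \mathbf e_{\alpha,i+1},$$
where $\mathbf e_{\alpha,s} = 0$. It has only simple poles and does not depend
on $n$. By~(\ref{choice}), the rank of $\V$ is at most
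$s\delta + sB \cdot \#\A \le 2sB \cdot \#\A$.

For $\alpha \in \A$ and $1 \le b < s$, define a holomorphic germ
$\ell_{\alpha,b}$ of the dual bundle at $O$ by
$$\mathbf y_{\nu,j} \mapsto \alpha^j\, Y^\nu_{j,b}(z/\alpha), \qquad
g(z/\alpha)\, \mathbf e_{\alpha,i} \mapsto \binom{b}{i} (-z/\alpha)^{b-i} g(z/\alpha),$$
and by zero on the summands with $i > b$ or with $\beta \ne \alpha$. It is
horizontal by~(\ref{Y}). The section
$$\sigma = \sum_{\nu,j} f_{\nu,j}\, \mathbf y_{\nu,j}
- \sum_{\alpha,i} g_{\alpha,i}(z/\alpha)\, \mathbf e_{\alpha,i}$$
has a pole of order at most $2n$ at $O$ and no other pole, and
$\ell_{\alpha,b}(\sigma) = S_{\alpha,b}$. By Steps 1 and 2, Lemma~\ref{shid} gives
$$\#\A \cdot (s-1) \cdot 9Bn \le 2sB \cdot \#\A \cdot 2n + c_{\V}.$$
Since $9(s-1) > 4s$, this is false for large $n$.
\end{Proof}

We can now put the three lemmas together.

\medskip

\noindent\emph{Proof of Theorem~\ref{main}.}
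For large $n$, Lemmas~\ref{height} and~\ref{nonzero} allow us to apply
Lemma~\ref{criterion}. Comparing the result with Lemma~\ref{small}, we get
$$c_7 N^2 - c_8 NL \le [F:\Q]\, \delta N \big( c_3 L \log s + \log \delta N + O_s(1) \big).$$
Recall that $N = ns$ and $L = 11Bn$. Divide by $Nn$ and let $n \to \infty$.
With~(\ref{choice}), this gives
$$s \le c_{10}\, \delta B \log s \le c_{11}\, \delta^{(2+\kappa)/(1+\kappa)} \log s.$$
Hence $\delta \ge c_{12} (s/\log s)^{\theta}$ with
$$\theta = \frac{1+\kappa}{2+\kappa}.$$
This is $3/5$ when $K = \Q$, and $2/3$ when $K$ is imaginary quadratic. The
dimension in the theorem is at least $\max(1, \delta - 1) \ge \delta/2$. The last
assertion follows on enlarging $F$ to contain the given number field.
\hfill$\square$

\section{The $p$-adic Hurwitz Numbers}

For an ordinary curve the theorem can be stated without modular forms. Let
$\E/\Q$ have good ordinary reduction at $p$, let $\omega$ be a minimal
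differential, and write
$$\wp(z) = \frac{1}{z^2} + \sum_{j \ge 4} h_j\, \frac{z^{j-2}}{(j-2)!}.$$
The rational numbers $j h_j$ are the Bernoulli--Hurwitz numbers of $\E$. They
play the part which the Bernoulli numbers play for the multiplicative group.

\begin{theorem}
For each $k \ge 1$ the limit $h^{*}_{-2k} = \lim_{n \to \infty} h_{n! - 2k}$
exists in $\Q_p$. The numbers $1, h^{*}_{-2}, \ldots, h^{*}_{-2s}$ span a
$\Q$-vector space of dimension $\gg (s/\log s)^{3/5}$, and of dimension
$\gg (s/\log s)^{2/3}$ if $\E$ has complex multiplication.
\end{theorem}

\begin{Proof}
For even $j \ge 4$ we have $h_j = 2E_j(\E,\omega)$, where
$E_j = \zeta(1-j)/2 + \sum \sigma_{j-1}(n) q^n$ is the Eisenstein series of level
one. The $q$-expansions of $E_{n!-2k}$ converge uniformly to that of $E_{-2k}$.
Let $C$ be the canonical subgroup. Choose an isomorphism from the formal group
of $\E$ to the formal multiplicative group. It pulls $dT/T$ back to
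$\Omega\omega$ for some unit $\Omega \in \C_p$. By the $q$-expansion principle
for $p$-adic modular functions~\cite{K2},
$$E_{n!-2k}(\E,\Omega\omega) \longrightarrow E_{-2k}(\E,C,\Omega\omega).$$
Since $\Omega^{n!} \to 1$, it follows that
$h^{*}_{-2k} = 2E_{-2k}(\E,C,\omega)$. Now apply Theorem~\ref{main} with
$F = \Q$.
\end{Proof}

The first example is the curve $y^2 = x^3 - x$, with $p \equiv 1 \bmod 4$. Here
$h_j = 2^j H_j/j$, where
$$H_4 = \frac{1}{10}, \qquad H_8 = \frac{3}{10}, \qquad H_{12} = \frac{567}{130}, \qquad \ldots$$
are the numbers by which Hurwitz evaluated the sums $\sum (a + bi)^{-j}$ over the
non-zero Gaussian integers. Up to normalization by the $p$-adic period, the
$h^{*}_{-2k}$ are non-critical values of Katz's $L$-function for $\Q(i)$. They
vanish for odd $k$. So for every prime $p \equiv 1 \bmod 4$, at least
$c_p (s/\log s)^{2/3}$ of the numbers $h^{*}_{-4}, h^{*}_{-8}, \ldots, h^{*}_{-4s}$
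are irrational once $s$ is large, with $c_p > 0$.

\end{document}
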